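\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{ex}[thm]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ra}{\rightarrow}
\newcommand{\longra}{\longrightarrow}
\newcommand{\sm}{\setminus}
\newcommand{\et}{\text{\rm\'et}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
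\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Stck}{Stck}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\begin{document}
\title{The motivic class of $B\mathrm{PGL}_p$ \\ and Noether's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The {\it expected class formula} for a connected linear algebraic
group $G$ over a field $k$ says that $\{BG\}=\{G\}^{-1}$ in the
Grothendieck ring of stacks. Bergh proved it for $\PGL_2$ and
$\PGL_3$, under mild hypotheses on $k$. We show that it does not
extend to $\PGL_p$ for all primes $p$. If it holds for $\PGL_p$ over
a field $k$ of characteristic zero, then Noether's problem for the
cyclic group $\Z/p$ has a positive answer over $k$. Hence over $\Q$
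the formula is false for $p=47,53,59$ and for every prime $p\ge 73$.

The obstruction is an ideal class in a cyclotomic field. It comes
from cycles of codimension two on $BG$, and for split semisimple $G$
we express it by the Galois action on the fundamental group of $G$.
We deduce that over any finitely generated field of characteristic
zero the formula fails for $\PGL_n$ for all but finitely many
squarefree $n$, and for a set of $n$ of density one.
\end{abstract}

\section{Introduction}
\label{s1}

Let $k$ be a field of characteristic zero, and $G$ a connected linear
algebraic $k$-group. Both $G$ and its classifying stack $BG$ have
classes in the {\it Grothendieck ring of stacks} $K_0(\Stck_k)$. Over
a finite field, Lang's theorem shows that the weighted number of
points of $BG$ is the reciprocal of the number of points of $G$. This
leads to the {\it expected class formula}
\begin{equation}
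\{BG\}\cdot\{G\}=1\quad\text{in $K_0(\Stck_k)$.}
\label{eq1}
\end{equation}
It holds if $G$ is {\it special}, that is, if all $G$-torsors are
Zariski locally trivial. Whether it holds for other groups is a
question going back to Behrend and Dhillon \cite{BeDh} and Ekedahl
\cite{Eked1}. The basic test case is $\PGL_n$, for which Bergh
\cite{Berg} proved \eqref{eq1} when $n=2,3$, under mild hypotheses on
$k$. One might hope to extend this at least to prime $n=p$, since
$B\PGL_p$ is retract rational by Saltman \cite{Salt}, so that its
unramified cohomology is trivial.

Our main result, Theorem \ref{thm51}, is that {\it if \eqref{eq1}
holds for $\PGL_p$ over $k$, then the field
$k(x_1,\ldots,x_p)^{\Z/p}$ is purely transcendental over $k$.} By
known results on Noether's problem, \eqref{eq1} is therefore false
over $\Q$ for $p=47,53,59$ and all primes $p\ge 73$. In
\S\ref{s52} we treat other split semisimple groups. Over a finitely
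generated field, \eqref{eq1} fails as soon as the order of the
fundamental group of $G$ has a large prime factor of moderate
multiplicity. This covers $\PGL_n$ for almost all $n$.

Here is an outline of the proof. Cycles modulo homological
equivalence on a smooth projective variety form finitely generated
Galois modules. From these we build in \S\ref{s3} an additive
invariant $\Theta$ of stacks, whose values are Laurent series with
coefficients in the class group of a cyclotomic field. It is zero on
$\{G\}^{-1}$ for split $G$. In \S\ref{s4} we compute the coefficient
of $\Theta(\{BG\})$ belonging to cycles of codimension two. This is
an Euler characteristic of a complex with three terms, defined using
a compactification of an approximation to $BG$. We know almost
nothing about the terms, but we can find the homology. For $\PGL_n$
the only part with nontrivial Galois action comes from the universal
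Brauer class. That class is Galois invariant, but it enters the
complex with a Tate twist, and so contributes the module $\mu_n$. For
$n=p$ this is the module which governs Noether's problem for $\Z/p$.

Our method has two limitations. It needs the Galois group to move
roots of unity, so it says nothing when $k$ is algebraically closed,
and over $\Q$ it does not decide the primes $5\le p\le 43$ and
$p=61,67,71$. Also, it does not decide whether $B\PGL_p$ is stably
rational.

Formula \eqref{eq1} is known for split $\SO_n$ by Dhillon and Young
\cite{DhYo} and Talpo and Vistoli \cite{TaVi}, and for
$G_2,\Spin_7,\Spin_8$ by Pirisi and Talpo \cite{PiTa}. The only
published counterexample we know is a nonsplit torus, due to Scavia
\cite{Scav1}. The closest earlier work to ours is Ekedahl's proof
\cite{Eked2} that $\{B(\Z/47)\}\ne 1$ over $\Q$. The idea of combining
Galois modules of cycles with the class group obstruction of Swan
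\cite{Swan} is his. He uses divisors, which give no information for
semisimple groups. Cycles of codimension two were used in a different
way, for finite groups over $\C$, by Scavia~\cite{Scav2}.

\section{Background material}
\label{s2}

We recall Grothendieck rings in \S\ref{s21}, weight complexes in
\S\ref{s22}, and some facts on cyclotomic fields in \S\ref{s23}.
Throughout $k$ has characteristic zero, $\Gamma=\Gal(\bar k/k)$, and
a {\it variety} is a reduced separated $k$-scheme of finite type.

\subsection{Grothendieck rings of varieties and stacks}
\label{s21}

\begin{dfn} The ring $K_0(\Var_k)$ is generated by isomorphism
classes $\{Z\}$ of varieties, with $\{Z\}=\{Z'\}+\{Z\sm Z'\}$ for
$Z'$ closed in $Z$, and multiplication given by products. Write
$\bL=\{\bA^1\}$. The ring $K_0(\Stck_k)$ is defined in the same way
from finite type algebraic $k$-stacks with affine stabilizers, with
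the extra relation $\{\mathfrak E\}=\bL^r\{\mathfrak X\}$ for a rank
$r$ vector bundle $\mathfrak E\ra\mathfrak X$.
\label{dfn21}
\end{dfn}

We use the next result in the form given by Ekedahl \cite[\S
1]{Eked1}. Earlier versions are due to Joyce \cite[\S 4.2]{Joyc},
To\"en \cite{Toen}, and Behrend and Dhillon~\cite{BeDh}.

\begin{thm} $K_0(\Stck_k)$ is the localization of $K_0(\Var_k)$ at
$\bL$ and $\bL^m-1$ for $m\ge 1$. If $\GL_r$ acts on a variety $Z$
then $\{[Z/\GL_r]\}=\{Z\}\{\GL_r\}^{-1}$, where
$\{\GL_r\}=\prod_{i=0}^{r-1}(\bL^r-\bL^i)$.
\label{thm22}
\end{thm}

Write $R_k$ for the subring of $K_0(\Stck_k)$ generated by
$\bL^{\pm 1}$ and the $(\bL^m-1)^{-1}$. If $G$ is split semisimple,
the Bruhat decomposition gives $\{G\}=\bL^s\prod_i(\bL^{m_i}-1)$,
where $s$ is the number of positive roots and the $m_i$ are the
degrees of the Weyl group. So \eqref{eq1} implies $\{BG\}\in R_k$. It
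is this weaker statement that we shall disprove.

\subsection{Motives and weight complexes}
\label{s22}

Write $\Chow(k)$ for the category of covariant Chow motives, and
$\DM(k)$ for Voevodsky's triangulated category of geometric motives,
which contains it. Both have {\it integer} coefficients. The
following facts are in Voevodsky~\cite[\S 4]{Voev}.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item A variety $Z$ has a {\it motive with compact support} $M^c(Z)$
in $\DM(k)$, which is the Chow motive $M(Z)$ if $Z$ is smooth and
projective.
\item $M^c$ is covariant for proper morphisms and contravariant for
finite flat ones. If $f$ is finite flat of degree $e$ then
$f_*f^*=e$.
\item For $Z'$ closed in $Z$ there is a distinguished triangle
$M^c(Z')\ra M^c(Z)\ra M^c(Z\sm Z')$. Also $M^c(Z\times\bA^1)\cong
M^c(Z)(1)[2]$.
\item If $Z$ is smooth of pure dimension $m$ then $M^c(Z)\cong
M(Z)^\vee(m)[2m]$. So by homotopy invariance, $M^c(E)\cong
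M^c(Z)(r)[2r]$ if $E\ra Z$ is a torsor under a vector bundle of rank
$r$.
\end{itemize}

A {\it good compactification} of a smooth quasiprojective variety $U$
is a smooth projective variety $X$ containing $U$ as a dense open
set, such that $X\sm U$ is a union of smooth divisors
$D_1,\ldots,D_s$ meeting transversely. These exist by resolution of
singularities. Write $D^{(a)}$ for the disjoint union of the $a$-fold
intersections of the $D_i$, with $D^{(0)}=X$. Weight complexes of
varieties were defined by Gillet and Soul\'e \cite{GiSo}, and
extended to motives by Bondarko \cite[\S 6]{Bond1}, \cite[\S 6]{Bond2}.

\begin{thm} There is an exact functor $w:\DM(k)\ra K^b(\Chow(k))$ to
the homotopy category of bounded complexes, which sends a Chow motive
to itself in degree zero, and is compatible with the twist $(1)[2]$.
For a good compactification as above, $w(M^c(U))$ is isomorphic to
\begin{equation}
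\cdots\longra M(D^{(2)})\longra M(D^{(1)})\longra M(X),
\label{eq2}
\end{equation}
with $M(D^{(a)})$ in homological degree $a$, and differentials the
alternating sums of the inclusions.
\label{thm23}
\end{thm}

Now let $k\subseteq\C$, and write $H^*(Z,\Z)$ for the singular
cohomology of $Z(\C)$. By comparison with \'etale cohomology,
$\Gamma$ acts on $H^*(Z,\Z(i))\otimes\hat\Z$. The Leray spectral
sequence of $U\ra X$, suitably renumbered, is the {\it weight
spectral sequence}
\begin{equation}
E_1^{-a,b}=H^{b-2a}\bigl(D^{(a)},\Z(2-a)\bigr)\Longrightarrow
H^{b-a}\bigl(U,\Z(2)\bigr).
\label{eq3}
\end{equation}
We have twisted it by $\Z(2)$ for later use. The differential $d_r$
has bidegree $(r,1-r)$, and $d_1$ is the alternating sum of Gysin
maps, so up to sign it is induced by \eqref{eq2}. After tensoring
with $\hat\Z$ the spectral sequence is $\Gamma$-equivariant. After
tensoring with $\Q$ it degenerates at $E_2$, by Deligne \cite[\S
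3.2]{Deli}.

\subsection{Cyclotomic fields and Noether's problem}
\label{s23}

Let $\cO$ be a Dedekind domain, with class group $\Cl(\cO)$ written
additively. Each finitely generated $\cO$-module $M$ has a {\it
Steinitz class} $\cl(M)\in\Cl(\cO)$. It is additive in exact
sequences, and $\cl(\fa)=[\fa]$, $\cl(\cO/\fa)=-[\fa]$ for nonzero
ideals $\fa$. For a bounded complex $M_\bullet$ of such modules, put
\begin{equation*}
\textstyle\cl(M_\bullet)=\sum_a(-1)^a\cl(M_a)
=\sum_a(-1)^a\cl\bigl(H_a(M_\bullet)\bigr).
\end{equation*}
This is additive in distinguished triangles.

{\it Noether's problem for $\Z/p$ over $k$} asks whether the field
$k(x_1,\ldots,x_p)^{\Z/p}$ of invariants under cyclic permutations is
purely transcendental over $k$. Swan \cite{Swan} showed that the
answer is no for $k=\Q$ and $p=47$. Part (a) below is due to Lenstra
\cite[\S 7]{Lens}, and part (b) to Plans~\cite{Plan}.

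\begin{thm} Let $p$ be a prime, and $d=[k(\mu_p):k]$.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[{\rm(a)}] Noether's problem for $\Z/p$ over $k$ has a positive
answer if and only if $\Z[\zeta_d]$ has a principal ideal of index
$p$.
\item[{\rm(b)}] For $k=\Q$ this holds if and only if $p\le 43$ or
$p=61,67,71$.
\end{itemize}
\label{thm24}
\end{thm}

In \S\ref{s52} we need a bound of Amoroso and Dvornicich \cite{AmDv}
for the absolute logarithmic Weil height $h$.

\begin{thm} If $\beta\ne 0$ lies in a cyclotomic field and is not a
root of unity, then $h(\beta)\ge(\log 5)/12$.
\label{thm25}
\end{thm}

\section{Invariants of stacks with values in class groups}
\label{s3}

We now construct the invariant $\Theta$. It is not a ring morphism,
but it is additive and intertwines $\bL$ with a formal variable $t$,
and this is enough to extend it from varieties to stacks.

\subsection{From Galois modules to ideal classes}
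\label{s31}

The construction depends on the following choices, which are in force
throughout \S\ref{s3}--\S\ref{s4}.

\begin{ass} Let $k$ be a subfield of $\C$, and $\bar k$ its algebraic
closure in $\C$. Fix an integer $d\ge 2$, and $\sigma\in\Gamma$ whose
image in each finite quotient of $\Gamma$ has order dividing a power
of $d$. Write $\Phi_d$ for the $d^{\rm th}$ cyclotomic polynomial,
and $\cO=\Z[x]/(\Phi_d)\cong\Z[\zeta_d]$.
\label{ass31}
\end{ass}

Such elements are easy to find. For any $\sigma_0\in\Gamma$, the
closure of $\langle\sigma_0\rangle$ is the product of its Sylow
subgroups. Let $\sigma$ be the component of $\sigma_0$ at the primes
dividing $d$. Then $\sigma$ satisfies the assumption, and has the
same image as $\sigma_0$ in any quotient of $\Gamma$ in which
$\sigma_0$ has order $d$.

\begin{dfn} A {\it $\Gamma$-module} will mean a finitely generated
abelian group on which $\Gamma$ acts through a finite quotient. For a
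$\Gamma$-module $M$, define
\begin{equation*}
F(M)=\Ker\bigl(\Phi_d(\sigma):M\ra M\bigr).
\end{equation*}
It is an $\cO$-module with $x$ acting as $\sigma$, and $F$ is an
additive functor.
\label{dfn32}
\end{dfn}

\begin{lem} {\rm(i)} If $M$ is torsion-free with trivial action then
$F(M)=0$.

\noindent{\rm(ii)} The functor $M\mapsto F(M)[1/d]$ is exact.
\label{lem33}
\end{lem}

\begin{proof} Part (i) holds as $\Phi_d(1)\ne 0$. For (ii), given a
short exact sequence, choose a power $m\ge d$ of $d$ such that
$\sigma^m$ acts trivially on it. As $x^m-1$ is separable modulo every
prime not dividing $d$, we have
\begin{equation*}
\textstyle\Z[1/d][x]/(x^m-1)=\prod_{e\mid m}\Z[1/d][x]/(\Phi_e),
\end{equation*}
and $\Phi_d$ is a unit in the factors with $e\ne d$. So $F(M)[1/d]$
is the summand of $M[1/d]$ cut out by the idempotent for $e=d$.
\end{proof}

\begin{ex} Let $p$ be a prime such that $\sigma$ acts on
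$\mu_p=\mu_p(\bar k)$ with order $d$, say by $\zeta\mapsto\zeta^a$.
Then $p\equiv 1\bmod d$, so $p$ splits completely in $\cO$, and
$\fp=(p,x-a)$ is a prime ideal of index $p$. On $\mu_{p^v}$ the order
of $\sigma$ is prime to $p$, and so is again $d$. The
$\Phi_e(\sigma)$ for proper divisors $e$ of $d$ act invertibly on
$\mu_{p^v}$, so $\Phi_d(\sigma)$ acts by zero. Hence
\begin{equation*}
F(\mu_{p^v})=\mu_{p^v}\cong\cO/\fp^v\quad\text{and}\quad
\cl\bigl(F(\mu_{p^v})\bigr)=-v[\fp].
\end{equation*}
\label{ex34}
\end{ex}

\subsection{The complexes $\cF_j(Z)$ and the invariant $\Theta$}
\label{s32}

\begin{dfn} Let $X$ be smooth and projective of pure dimension $m$.
Write $A^i(X)=A_{m-i}(X)$ for the image of the cycle map
\begin{equation*}
\mathrm{CH}^i(X_{\bar k})\longra H^{2i}\bigl(X,\Z(i)\bigr).
\end{equation*}
It is finitely generated. It is preserved by $\Gamma$ inside
$H^{2i}(X,\Z(i))\otimes\hat\Z$, and its generators are defined over a
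finite extension of $k$, so it is a $\Gamma$-module. Correspondences
over $k$ act on these groups. Thus $A_j$ extends to an additive
functor from $\Chow(k)$ to $\Gamma$-modules, with
$A_j(M(1)[2])=A_{j-1}(M)$.

For any variety $Z$, apply $A_j$ and $F$ term by term to define
\begin{equation*}
\cA_j(Z)=A_j\bigl(w(M^c(Z))\bigr)\quad\text{and}\quad
\cF_j(Z)=F\bigl(\cA_j(Z)\bigr).
\end{equation*}
These are bounded complexes of $\Gamma$-modules and of $\cO$-modules,
well-defined up to homotopy. If $Z$ has pure dimension $m$ we also
write $\cA^i(Z)=\cA_{m-i}(Z)$ and $\cF^i(Z)=\cF_{m-i}(Z)$.
\label{dfn35}
\end{dfn}

Since $F$ is not exact, it matters that $\cA_j(Z)$ is defined up to
homotopy, and not just up to quasi-isomorphism.

\begin{prop} The complexes $\cF_j(Z)$ have the following properties.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[{\rm(i)}] For $Z'$ closed in $Z$ there is a distinguished
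triangle $\cF_j(Z')\ra\cF_j(Z)\ra\cF_j(Z\sm Z')$. Also
$\cF_j(Z\times\bA^1)\cong\cF_{j-1}(Z)$.
\item[{\rm(ii)}] $\cF_j(Z)\cong 0$ unless $0\le j\le\dim Z$.
\item[{\rm(iii)}] Let $Z$ be smooth of pure dimension, $E\ra Z$ a
torsor under a vector bundle, and $E'\subseteq E$ an open set whose
complement has codimension greater than $i$. Then
$\cF^i(E')\cong\cF^i(Z)$.
\end{itemize}
\label{prop36}
\end{prop}

\begin{proof} An additive functor induces an exact functor on
homotopy categories, so (i) follows from \S\ref{s22}. Part (ii) is
clear for smooth projective $Z$. Any $Z$ shares a dense open set with
a smooth projective variety, so the general case follows from (i) by
induction on dimension. In (iii) we have $\cF^i(E)\cong\cF^i(Z)$ by
\S\ref{s22}, and $\cF^i(E)\cong\cF^i(E')$ by (i) and (ii).
\end{proof}

Write $\Cl(\cO)((t^{-1}))$ for the group of series $\sum_{j\le
j_0}c_jt^j$ with $c_j\in\Cl(\cO)$.

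\begin{thm} There is a unique additive map
$\Theta:K_0(\Stck_k)\ra\Cl(\cO)((t^{-1}))$ such that
$\Theta(\bL y)=t\,\Theta(y)$ for all $y$, and
\begin{equation}
\textstyle\Theta(\{Z\})=\sum_j\cl\bigl(\cF_j(Z)\bigr)t^j
\label{eq4}
\end{equation}
for varieties $Z$. It vanishes on $R_k$. If a reductive group $G$
acts on an affine variety $Z$, then $\Theta(\{[Z/G]\})$ has degree at
most $\dim Z-\dim G$.
\label{thm37}
\end{thm}

\begin{proof} By Proposition \ref{prop36}(i),(ii), equation
\eqref{eq4} defines a $\Z[\bL]$-linear map on $K_0(\Var_k)$, where
$\bL$ acts on the target as $t$. As $t$ and $t^m-1$ are units in
$\Z((t^{-1}))$, they act invertibly on the target. So the map extends
uniquely to the localization, which is $K_0(\Stck_k)$ by Theorem
\ref{thm22}. Lemma \ref{lem33}(i) gives $\Theta(1)=0$, and hence
$\Theta(R_k)=0$.

For the last part, embed $G$ in $\GL_r$. Then
$[Z/G]\cong[Z'/\GL_r]$, where $Z'=(Z\times\GL_r)/G$ is an affine
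variety of dimension $\dim Z-\dim G+r^2$. Now $\Theta(\{Z'\})$ has
degree at most $\dim Z'$, and $\{\GL_r\}$ is a monic polynomial in
$\bL$ of degree~$r^2$.
\end{proof}

\section{Cycles of codimension two on $BG$}
\label{s4}

In this section $G$ is a split semisimple $k$-group. Let $C$ be its
{\it fundamental group}, the kernel of the simply connected cover
$\tilde G\ra G$. It lies in a split torus, so
$C\cong\mu_{n_1}\times\cdots\times\mu_{n_s}$. We also write $C$ for
the $\Gamma$-module $C(\bar k)$. For $G=\PGL_n$ we have $C=\mu_n$.

\begin{dfn} Write $\theta(G)\in\Cl(\cO)$ for the coefficient of
$t^{-\dim G-2}$ in $\Theta(\{BG\})$.
\label{dfn41}
\end{dfn}

Let $N\ge 4$. By Totaro \cite[Rem.~1.4]{Tota} there is a
representation $V$ of $G$, and an invariant open set $V^\circ$ with
complement of codimension at least $N$, such that $V^\circ$ is a
$G$-torsor over a smooth quasiprojective variety $U$. Then
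\begin{equation*}
\bL^{\dim V}\{BG\}=\{U\}+\{[(V\sm V^\circ)/G]\}.
\end{equation*}
By Theorem \ref{thm37}, the last term does not affect the coefficient
of $t^{\dim U-2}$ in $\Theta$. Therefore
\begin{equation}
\theta(G)=\cl\bigl(\cF^2(U)\bigr).
\label{eq5}
\end{equation}
Fix a good compactification $X$ of $U$. By Theorem \ref{thm23},
$\cA^2(U)$ is the complex
\begin{equation}
A^0(D^{(2)})\longra A^1(D^{(1)})\longra A^2(X)
\label{eq6}
\end{equation}
in degrees $2,1,0$. We find its homology in
\S\ref{s41}--\S\ref{s42}, and deduce $\theta(G)$ in~\S\ref{s43}.

\subsection{The cohomology of $U$ in low degrees}
\label{s41}

As $V^\circ(\C)$ is $(2N-2)$-connected, $U(\C)$ has the same homotopy
and cohomology as the classifying space of $G(\C)$ in degrees at most
$4$.

\begin{lem} {\rm(i)} $H^1(U,\Z)=H^2(U,\Z)=0$.

\noindent{\rm(ii)} $H^3(U,\Z(2))$ is finite, and isomorphic to $C$ as
a $\Gamma$-module.

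\noindent{\rm(iii)} $H^4(U,\Z(2))$ is torsion-free, and $\Gamma$ acts
trivially on $H^4(U,\Z(2))\otimes\hat\Z$.
\label{lem42}
\end{lem}

\begin{proof} We have $\pi_1(U(\C))=0$,
$\pi_2(U(\C))=\pi_1(G(\C))=C$ and $\pi_3(U(\C))=\pi_2(G(\C))=0$. By
the Hurewicz theorem $H_1(U,\Z)=0$, $H_2(U,\Z)=C$ and $H_3(U,\Z)=0$.
So (i) holds, $H^3(U,\Z)=\Hom(C,\Q/\Z)$, and $H^4(U,\Z)$ is
torsion-free.

The obstruction to lifting $V^\circ\ra U$ to a $\tilde G$-torsor is a
class in $H^2_\et(U,C)$. Over $\C$ it gives the isomorphism
$H_2(U,\Z)\ra C$ above. Pushing it forward by characters of $C$
therefore gives an equivariant isomorphism
\begin{equation*}
\hat C=\Hom(C,\mathbb G_m)\longra H^2_\et\bigl(U_{\bar k},\Q/\Z(1)\bigr)
\cong H^3\bigl(U,\Z(1)\bigr).
\end{equation*}
The last map is the Bockstein, which is bijective as $H^2(U,\Q)$ and
$H^3(U,\Q)$ vanish. Since $\hat C=\prod_i\Z/n_i$ has trivial action,
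twisting once more gives $H^3(U,\Z(2))\cong\prod_i\mu_{n_i}$. This
proves (ii).

Finally, $H^4(U,\Q(2))$ is spanned by the second Chern classes of the
adjoint representations of the simple factors of $G$. These are
defined over $k$, and so are $\Gamma$-invariant. As there is no
torsion, (iii) follows.
\end{proof}

The next proof adapts the device of restricting to abelian subgroups
with two generators, which Bogomolov \cite{Bogo} used to compute
unramified Brauer groups. We need a statement about all of
$H^3(X,\Z)$, and not just its torsion.

\begin{lem} The restriction $H^3(X,\Z)\ra H^3(U,\Z)$ is zero.
\label{lem43}
\end{lem}

\begin{proof} We may work over $\C$. For a finite abelian subgroup
$B\subset G(\C)$, put $U_B=V^\circ/B$. It maps to $U$, and the
induced map
\begin{equation}
\Lambda^2B=H_2(U_B,\Z)\longra H_2(U,\Z)=C
\label{eq7}
\end{equation}
sends $b\wedge b'$ to the commutator of lifts of $b,b'$ to $\tilde
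G$, up to a sign convention.

Every $z\in C$ is in the image of \eqref{eq7} for some $B$. Indeed,
$z$ lies in a compact form of $\tilde G$, and is a commutator there
by Got\^o's theorem \cite{Goto}. So it is the commutator of lifts of
commuting semisimple elements $b,b'\in G(\C)$. The Zariski closure of
$\langle b,b'\rangle$ is diagonalizable, so it is the product of a
torus and a finite group $B$. The commutator pairing on it takes
values in the finite group $C$, and so is trivial when either
argument lies in the torus. Hence we may replace $b,b'$ by their
components in $B$. Dualizing, we see that
\begin{equation*}
\textstyle H^3(U,\Z)\longra\prod_BH^3(U_B,\Z)\quad\text{is injective.}
\end{equation*}

It remains to show that each $u\in H^3(X,\Z)$ pulls back to zero on
$U_B$. Diagonalizing the action of $B$ makes $V/B$ an affine toric
variety, with $U_B$ open in its smooth locus. So $U_B$ is open in a
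smooth projective toric variety $X'$, and $H^3(X',\Z)=0$. Choose a
smooth projective $X''$ and a birational morphism $f:X''\ra X'$,
which is an isomorphism over $U_B$, such that $U_B\ra X$ extends to
$g:X''\ra X$. Then $g^*u$ and $f_*g^*u$ have the same restriction to
$U_B$, and $f_*g^*u=0$.
\end{proof}

\subsection{The homology of $\cA^2(U)$}
\label{s42}

\begin{prop} The complex \eqref{eq6} has $H_2=0$ and $H_1\cong C$ as
$\Gamma$-modules, and $H_0$ is torsion-free with trivial
$\Gamma$-action.
\label{prop44}
\end{prop}

\begin{proof} The complex \eqref{eq6} is a subcomplex of the row
$b=4$ of \eqref{eq3}, which is
\begin{equation}
H^0(D^{(2)},\Z)\overset{\delta}{\longra}
H^2\bigl(D^{(1)},\Z(1)\bigr)\overset{\gamma}{\longra}
H^4\bigl(X,\Z(2)\bigr).
\label{eq8}
\end{equation}
We first compute the homology of \eqref{eq8}. The groups
$E_2^{-2,4}$, $E_2^{-2,5}$ and $E_2^{-3,6}$ are subgroups of
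$H^0(D^{(2)},\Z)$, $H^1(D^{(2)},\Z)$ and $H^0(D^{(3)},\Z(-1))$, since
the terms to their left are zero. So they are torsion-free. By
degeneration over $\Q$, after tensoring with $\Q$ they become
subquotients of $H^2(U,\Q)$ or $H^3(U,\Q)$, which vanish by Lemma
\ref{lem42}. Hence
\begin{equation}
E_2^{-2,4}=E_2^{-2,5}=E_2^{-3,6}=0.
\label{eq9}
\end{equation}

Let $r\ge 2$. The differentials $d_r$ leaving the positions $(0,4)$
and $(-1,4)$ have zero target. The one arriving at $(0,4)$ comes from
$(-r,r+3)$. This term is zero by \eqref{eq9} if $r=2,3$, and is a
subquotient of $H^{3-r}(D^{(r)})=0$ if $r\ge 4$. The one arriving at
$(-1,4)$ comes from a subquotient of $H^{1-r}(D^{(r+1)})=0$. So
$E_2=E_\infty$ in both positions. In particular $E_2^{0,4}$ is a
subgroup of $H^4(U,\Z(2))$. The graded pieces of $H^3(U,\Z(2))$ lie
in the positions $(0,3)$, $(-1,4)$, $(-2,5)$ and $(-3,6)$. The first
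is zero by Lemma \ref{lem43}, and the last two by \eqref{eq9}. Thus
\begin{equation}
\Ker\delta=0,\qquad
\Ker\gamma/\mathop{\rm Im}\delta\cong H^3\bigl(U,\Z(2)\bigr),\qquad
\mathop{\rm Coker}\gamma\subseteq H^4\bigl(U,\Z(2)\bigr).
\label{eq10}
\end{equation}

Now we compare \eqref{eq6} with \eqref{eq8}. Their first terms are
equal. We claim that
\begin{equation}
\gamma^{-1}\bigl(A^2(X)\bigr)=A^1(D^{(1)}).
\label{eq11}
\end{equation}
The inclusion $\supseteq$ is clear. As $H^3(U,\Z)$ is finite,
\eqref{eq10} shows that $\Ker\gamma\otimes\C=\mathop{\rm
Im}\delta\otimes\C$, which consists of classes of Hodge type $(1,1)$.
Suppose $\gamma(u)$ is algebraic. Since $\gamma$ is a morphism of
Hodge structures, the components $u^{2,0},u^{0,2}$ lie in
$\Ker\gamma\otimes\C$, so they are zero. By the Lefschetz theorem on
integral $(1,1)$-classes, $u$ is the class of a divisor. We may take
it to be defined over $\bar k$, as N\'eron--Severi groups are
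unchanged by passing from $\bar k$ to $\C$. This proves \eqref{eq11}.

By \eqref{eq11}, the inclusion of \eqref{eq6} in \eqref{eq8} is
bijective on $H_2$ and $H_1$, and injective on $H_0$. This inclusion
and the maps in \eqref{eq10} are $\Gamma$-equivariant after tensoring
with $\hat\Z$. The proposition now follows from Lemma
\ref{lem42}(ii),(iii).
\end{proof}

\subsection{Computing $\theta(G)$}
\label{s43}

Proposition \ref{prop44} and Lemma \ref{lem33} determine the homology
of $\cF^2(U)$ after inverting $d$. But inverting $d$ can lose the
whole obstruction: for example, the class group of $\Z[\zeta_{46}]$
is generated by a prime above $2$. For $\PGL_n$ a transfer argument
lets us avoid this.

\begin{prop} Let $G=\PGL_n$ and $N\ge n+2$. Then the homology of
$\cF^2(U)$ is annihilated by a power of $n$.
\label{prop45}
\end{prop}

\begin{proof} Let $\pi:Y=(V^\circ\times\bP^{n-1})/G\ra U$ be the
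associated Severi--Brauer scheme. We first show that
\begin{equation}
\cF^i(Y)\cong 0\quad\text{for all $i<N$.}
\label{eq12}
\end{equation}
We have $Y=V^\circ/P$, where $P$ is the stabilizer of a point of
$\bP^{n-1}$. It has Levi subgroup $H\cong\GL_{n-1}$, and
$Y_1=V^\circ/H\ra Y$ is a torsor under a vector bundle. Let $W$ be
the space of $(n-1)\times r$ matrices and $W^\circ$ the open set of
matrices of rank $n-1$, with $r$ so large that $W\sm W^\circ$ has
codimension at least $N$. Then $(V^\circ\times W^\circ)/H$ is open in
a vector bundle over $Y_1$, and also in a vector bundle over the
Grassmannian $W^\circ/H$. In both cases the complement has
codimension at least $N$. So Proposition \ref{prop36}(iii) gives
$\cF^i(Y)\cong\cF^i(W^\circ/H)$ for $i<N$. This is zero by Lemma
\ref{lem33}(i), since $A^i(W^\circ/H)$ has a basis of Schubert
classes defined over $k$.

Next we construct a smooth closed subvariety $Z\subset Y$, finite and
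flat over $U$ of degree a power of $n$. This is a standard slicing
argument, as in Kresch and Vistoli \cite{KrVi}. Twisting the relative
anticanonical bundle of $\pi$ by a line bundle from $U$, we embed $Y$
in a projective space so that the fibres of $\pi$ have degree
$n^{n-1}$. Let $m\ge\dim U$ be a power of $n$. Vanishing on a given
variety of positive dimension imposes at least $m+1>\dim U$
conditions on forms of degree $m$. So if $Y'\subseteq Y$ is closed
and all components of all geometric fibres of $Y'\ra U$ have positive
dimension, a general form of degree $m$ vanishes on none of these
components. Cutting $Y$ by $n-1$ general such forms in turn, we get
$Z$ finite over $U$. It is smooth of pure dimension $\dim U$ by
Bertini's theorem, so it is flat over $U$, and its degree is
$e=(mn)^{n-1}$.

Flat pullback to $Z$ followed by proper pushforward gives morphisms
\begin{equation*}
M^c(U)\longra M^c(Z)\longra M^c(Y)\longra M^c(U)
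\end{equation*}
with composite $e$. Put $j=\dim U-2$. Then multiplication by $e$ on
$\cF_j(U)=\cF^2(U)$ factors up to homotopy through
$\cF_j(Y)=\cF^{n+1}(Y)$, which is zero by \eqref{eq12}.
\end{proof}

\begin{thm} Let Assumption \ref{ass31} hold.
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[{\rm(a)}] If $G$ is split semisimple with fundamental group
$C$, then $\theta(G)$ and $-\cl(F(C))$ have the same image in
$\Cl(\cO[1/d])$.
\item[{\rm(b)}] If $n$ is prime to $d$, then
$\theta(\PGL_n)=-\cl(F(\mu_n))$ in $\Cl(\cO)$.
\end{itemize}
\label{thm46}
\end{thm}

\begin{proof} By Lemma \ref{lem33} and Proposition \ref{prop44},
\begin{equation*}
H_a\bigl(\cF^2(U)\bigr)[1/d]\cong F\bigl(H_a(\cA^2(U))\bigr)[1/d]\cong
\begin{cases} F(C)[1/d], & a=1,\\ 0, & \text{otherwise.}\end{cases}
\end{equation*}
With \eqref{eq5} this gives (a). For (b), take $N\ge n+2$. Both
$H_a(\cF^2(U))$ and $F(\mu_n)$ are annihilated by a power of $n$, by
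Proposition \ref{prop45}, so inverting $d$ does not change them. Thus
$\cF^2(U)$ has homology $F(\mu_n)$ in degree one and zero elsewhere,
and (b) follows from~\eqref{eq5}.
\end{proof}

\section{Failure of the class formula}
\label{s5}

If $\{BG\}\in R_k$, and in particular if \eqref{eq1} holds, then
Theorem \ref{thm37} gives $\theta(G)=0$ for every choice of
$d,\sigma$. We now choose these so as to obtain a contradiction.

\subsection{The groups $\PGL_p$}
\label{s51}

\begin{thm} Let $k$ be any field of characteristic zero, and $p$ a
prime. Suppose that $\{B\PGL_p\}=\{\PGL_p\}^{-1}$ in $K_0(\Stck_k)$,
or just that $\{B\PGL_p\}\in R_k$. Then Noether's problem for $\Z/p$
has a positive answer over $k$.
\label{thm51}
\end{thm}

\begin{proof} An identity in $K_0(\Stck_k)$ follows from finitely
many of the defining relations, so the hypothesis holds over a
finitely generated subfield of $k$. A positive answer to Noether's
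problem over this subfield gives one over $k$. So we may suppose
$k\subseteq\C$.

Let $d=[k(\mu_p):k]$. If $d=1$ the result is immediate from Theorem
\ref{thm24}(a). Otherwise, as explained after Assumption \ref{ass31},
we can choose $\sigma$ satisfying that assumption and generating
$\Gal(k(\mu_p)/k)$. As $d$ divides $p-1$, Theorem \ref{thm46}(b) and
Example \ref{ex34} give
\begin{equation*}
\theta(\PGL_p)=[\fp]\quad\text{in $\Cl(\cO)$,}
\end{equation*}
where $\fp$ is an ideal of index $p$. But $\theta(\PGL_p)=0$ by
Theorem \ref{thm37}. So $\fp$ is principal, and Theorem
\ref{thm24}(a) applies.
\end{proof}

Combining this with Theorem \ref{thm24}(b) gives:

\begin{cor} If $p=47,53,59$ or $p\ge 73$ is prime, then
$\{B\PGL_p\}\notin R_\Q$. In particular,
$\{B\PGL_p\}\ne\{\PGL_p\}^{-1}$ in $K_0(\Stck_\Q)$.
\label{cor52}
\end{cor}

The first case can be checked without Theorem \ref{thm24}, by Swan's
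calculation \cite{Swan}.

\begin{ex} Take $k=\Q$, $p=47$ and $d=46$, so that
$\cO=\Z[\zeta_{23}]$. If $\fp$ had a generator, its norm to
$\Q(\sqrt{-23})$ would be an algebraic integer $(a+b\sqrt{-23})/2$ of
norm $47$. But $a^2+23b^2=188$ has no solution in integers, as none
of $188,165,96$ is a square. So $\theta(\PGL_{47})\ne 0$.
\label{ex53}
\end{ex}

The obstruction is also visible on a familiar variety.

\begin{ex} Let $p$ be as in Corollary \ref{cor52}, and $S$ the moduli
space over $\Q$ of absolutely irreducible pairs of $p\times p$
matrices, up to simultaneous conjugation. The pairs with a common
invariant subspace of dimension $e$, for $0<e<p$, have codimension at
least $e(p-e)\ge 3$, and the irreducible pairs form a
$\PGL_p$-torsor over $S$. The argument for \eqref{eq5}, with $d=p-1$,
shows that the coefficient of $t^{\dim S-2}$ in $\Theta(\{S\})$ is
$[\fp]\ne 0$. Hence $\{S\}$ is not a polynomial in $\bL$ in
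$K_0(\Var_\Q)$. In contrast, Reineke \cite{Rein} proved that the
number of points of this moduli space over $\mathbb F_q$ is a
polynomial in~$q$.
\label{ex54}
\end{ex}

\subsection{Other split semisimple groups}
\label{s52}

For general $G$ we must work in $\Cl(\cO[1/d])$. Following Plans
\cite{Plan}, we use the height bound of Theorem \ref{thm25} to show
that an ideal of small norm is not principal. One further step is
needed, to eliminate the primes dividing $d$.

\begin{thm} Let $k$ be a finitely generated field of characteristic
zero. Then there exists $p_0$ with the following property. Let $G$ be
a split semisimple $k$-group with fundamental group $C$, and suppose
some prime $p\ge p_0$ divides $|C|$ exactly $v$ times, where $1\le
v\le\sqrt p$. Then $\{BG\}\notin R_k$, so that
$\{BG\}\ne\{G\}^{-1}$.
\label{thm55}
\end{thm}

\begin{proof} Embed $k$ in $\C$. As $k$ is finitely generated, the
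cyclotomic character $\Gamma\ra\hat\Z^\times$ has open image. Take
$p_0\ge 29$ so large that the image contains the factor $\Z_p^\times$
for all $p\ge p_0$. Suppose $G,p,v$ are as in the theorem, but
$\{BG\}\in R_k$. We will bound $p$ by an absolute constant, which
proves the theorem after increasing~$p_0$.

Put $d=p-1$ if $p\equiv 1\bmod 4$, and $d=(p-1)/2$ otherwise. Then
$d>12$ and $d\not\equiv 2\bmod 4$. Choose $\sigma$ as in Assumption
\ref{ass31} whose image in $\hat\Z^\times$ is an element of order $d$
in $\Z_p^\times$. It acts trivially on the prime-to-$p$ part $C'$ of
$C$. So $F(C')$ is annihilated by $\Phi_d(1)$, which divides $d$.
Theorem \ref{thm46}(a) and Example \ref{ex34} now show that
$v[\fp]=0$ in $\Cl(\cO[1/d])$. That is,
\begin{equation}
\fp^v\fa=(\alpha)
\label{eq13}
\end{equation}
for some $\alpha\in\Q(\zeta_d)^\times$ and some fractional ideal
$\fa$ supported on primes dividing~$d$.

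Write $d=\prod_{i=1}^\omega\ell_i^{e_i}$ for distinct primes
$\ell_i$. Then $\Delta=\Gal(\Q(\zeta_d)/\Q)$ is the product of the
inertia groups $\Delta_i=(\Z/\ell_i^{e_i})^\times$. Each
$\ell_i^{e_i}$ is at least $3$, so each $\Delta_i$ has an odd
character. As $d>12$, some $\ell_i^{e_i}$ is at least $5$, and this
$\Delta_i$ also has a nontrivial even character. Therefore $\Delta$
has an odd character $\chi$ which is nontrivial on every $\Delta_i$.
Choose $\tau_i\in\Delta_i$ with $\chi(\tau_i)\ne 1$, let $c$ be
complex conjugation, and define
\begin{equation*}
\textstyle\xi=(1-c)\prod_{i=1}^\omega(1-\tau_i)\in\Z[\Delta]
\quad\text{and}\quad\beta=\alpha^\xi.
\end{equation*}
Then $\xi\ne 0$, as $\chi(\xi)\ne 0$.

Since $\tau_i$ fixes every prime above $\ell_i$, we have
$\fa^\xi=(1)$, so \eqref{eq13} gives $(\beta)=\fp^{v\xi}$. The group
$\Delta$ permutes the primes above $p$ freely, so $(\beta)\ne(1)$,
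and $\beta$ is not a root of unity. Because of the factor $1-c$, all
conjugates of $\beta$ have absolute value $1$. Also $\xi$ is a signed
sum of $2^{\omega+1}$ elements of $\Delta$, half with each sign, so
the denominator of $(\beta)$ has norm at most $p^{2^\omega v}$. Hence
Theorem \ref{thm25} yields
\begin{equation*}
\frac{\log 5}{12}\le h(\beta)\le\frac{2^\omega v\log p}{\varphi(d)}
\le\frac{2^\omega\sqrt p\,\log p}{\varphi(d)}.
\end{equation*}
But $2^\omega/\varphi(d)=O(d^{-3/4})$ and $d\ge(p-1)/2$, so the right
hand side tends to zero as $p\ra\infty$. This bounds $p$.
\end{proof}

\begin{cor} Let $k$ be a finitely generated field of characteristic
zero. Then $\{B\PGL_n\}\ne\{\PGL_n\}^{-1}$ in $K_0(\Stck_k)$ for all
but finitely many squarefree $n$, and for a set of $n$ of natural
density one.
\label{cor56}
\end{cor}

\begin{proof} By Theorem \ref{thm55}, the formula fails whenever some
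prime $p\ge p_0$ divides $n$ exactly once. Only finitely many
squarefree $n$ have no such prime. The set of all $n$ with no such
prime has upper density at most $\prod_{p_0\le p\le
y}(1-p^{-1}+p^{-2})$ for every $y$, and this tends to zero as
$y\ra\infty$.
\end{proof}

\end{document}
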